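\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\II}{\mathbb I}
\newcommand{\FF}{\mathbb F}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\diag}{\operatorname{diag}}
\allowdisplaybreaks

\begin{document}

\title{Latent Class Recovery with Many Classes:\\ Polynomial Time at the Optimal Separation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Latent class models are a standard tool for clustering subjects from their binary responses to $J$ items. With $K$ classes of comparable size, a squared separation of order $\log K$ is enough for accurate recovery. The polynomial-time methods known so far need either a separation that is a power of $K$ or a nondegeneracy condition on the item parameters. We show that the cost of closing this gap is governed by the effective number $s$ of items on which two classes differ. For $s\ge\log^{10}K$, we give a two-stage algorithm that works at squared separation $C\log K$ and whose running time depends on $J$ and $K$ as $(JK)^{O(1+\log K/\log s)}$. It needs no rank condition, uses a number of subjects nearly linear in $J$, and finds $K$ itself. When the squared separation is of larger order than $\log K$, it attains the error exponent of the Bayes classifier that knows the parameters. The algorithm is polynomial whenever $s\ge K^{\epsilon}$ for a fixed $\epsilon>0$. Conversely, we prove that statistical query algorithms need $J^{\Omega(\log K/\log s)}$ resources at this separation, so that none of them is polynomial when $s=K^{o(1)}$.
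\end{abstract}

\noindent\textbf{Keywords}: Computational limit; Latent class model; Moment tensor; Spectral clustering; Statistical query.

\section{Introduction}\label{sec:intro}

A latent class model \citep[LCM,][]{goodman} explains the responses of $N$ subjects to $J$ items by an unobserved class that takes one of $K$ values. Given the class, the responses are independent. A basic question is how distinct the classes must be for a feasible algorithm to recover them as accurately as an oracle who knows the item parameters.

Let $\Delta$ be the smallest Euclidean distance between the parameter vectors of two classes. \citet{lyugu} showed that spectral clustering followed by one likelihood update attains the minimax error exponent. Their theorem requires $\Delta^2\gg K^2$ and an item parameter matrix of rank $K$. The oracle needs only $\Delta^2\gtrsim\log K$. The difference matters when there are many classes, for example when a class is a pattern of several binary attributes.

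To our knowledge, no existing method closes this gap in polynomial time. Semidefinite relaxations of $K$-means need $\Delta^2\gtrsim K$ \citep{gv}. Sum-of-squares methods are polynomial when $\Delta\ge K^{\epsilon}$, and become quasi-polynomial at logarithmic separation \citep{hl,kss,dhpt}. The spectral method of \citet{jo} needs a rank condition. The general algorithms of \citet{fos} and \citet{cm} have a power of $K$ in the exponent of $J$.

Much more is known for Gaussian mixtures with identity covariance. \citet{ll} introduced an implicit representation of moment tensors of growing order, and used it to cluster in polynomial time at $\Delta^2\ge\log^{1+c}K$. \citet{dk} reached $\Delta^2\gtrsim\log K$ when all pairwise distances are comparable. \citet{dodao} estimate the density in polynomial time without any separation. These methods remove a known noise distribution from the moments. In an LCM the noise depends on the unknown class, and moments of the parameters that involve an item twice cannot be read off the data.

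In this paper, we show that this obstacle is real and determine its cost. The relevant quantity is the \emph{spread} $s$, the effective number of items on which two classes differ. Our method has two stages:
\begin{enumerate}
\item \emph{Initialization:} Locate the classes at successively finer scales. At each scale, build from moments of distinct items a test of whether two subjects belong to nearby classes.
\item \emph{Refinement:} Assign each subject to the class of largest estimated likelihood.
\end{enumerate}
For classes of comparable size, the method works at $\Delta^2\ge C\log K$ with a universal constant $C$, and the exponent of its running time is of order $1+\log K/\log s$. It is therefore polynomial when $s\ge K^\epsilon$, however weak the individual items are. Since $s\ge\Delta^2$, this includes the whole range $\Delta\ge K^{\epsilon}$ covered by sum-of-squares methods. We also prove a statistical query lower bound whose exponent has the same order.

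We build on several earlier ideas. Iterated projection of tensor powers, and the use of a moment tensor to test the difference of two observations, come from \citet{ll} and \citet{dk}. Random splitting of the items under a spreading condition was used by \citet{cr}, with a separation polynomial in $K$. Localizing on one independent view and estimating on another also appears in \citet{dodao}. The second stage is that of \citet{lyugu}. The main new ingredient is an approximate positivity inequality for moment tensors whose repeated indices have been deleted.

Section~\ref{sec:model} defines the model and Section~\ref{sec:method} describes the algorithm. Section~\ref{sec:theory} states the upper and lower bounds, and Section~\ref{sec:disc} lists what remains open. All proofs are in the Appendix.

\paragraph{Notation.}
We write $[n]=\{1,\dots,n\}$. For a vector, matrix or tensor, $\|\cdot\|$ is the Euclidean norm of its entries. We use $\|\cdot\|_1$ and $\|\cdot\|_4$ for the $\ell_1$ and $\ell_4$ norms, $\|\cdot\|_{\rm op}$ for the operator norm, and $\|\cdot\|_{L^q}$ for the norm of a random variable. The restriction of $x$ to an index set $A$ is $x_A$, and $\Pi_V$ is the orthogonal projection onto $V$. The tensor $T^\circ$ is obtained from $T$ by setting to zero every entry that has a repeated index. Constants in $O(\cdot)$ and $\lesssim$ are universal. Running times count operations on real numbers, with Gaussian draws at unit cost and singular value decompositions at polynomial cost.

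\section{Latent Class Model with Many Classes}\label{sec:model}

We observe independent response vectors $R_1,\dots,R_N\in\{0,1\}^J$. Subject $i$ has a latent label $z_i^\star\in[K]$, where $K\ge2$ and $\PP(z_i^\star=k)=p_k$. Given $z_i^\star=k$, the vector $R_i$ has the product Bernoulli law $P_k$ with mean $\theta_k$, the $k$-th column of $\Theta\in[0,1]^{J\times K}$. The loss of an estimate $\hat z$ is
\[
\ell(\hat z,z^\star)=\min_{\pi}\frac1N\sum_{i=1}^N\II\{\hat z_i\ne\pi(z_i^\star)\},
\]
where $\pi$ ranges over the permutations of $[K]$.

Put $d_{kl}=\theta_k-\theta_l$. The separation and the spread of the model are
\[
\Delta=\min_{k\ne l}\|d_{kl}\|,\qquad
s(\Theta)=\min_{k\ne l}\frac{\|d_{kl}\|^4}{\|d_{kl}\|_4^4}.
\]
If $d_{kl}$ has $s$ nonzero entries of equal magnitude, the ratio equals $s$ whatever that magnitude is. We always have $\Delta^2\le s(\Theta)\le J$.

The accuracy of the oracle is determined by the Chernoff information
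\[
D^\star=\min_{k\ne l}D_{kl},\qquad
D_{kl}=-\min_{0\le\alpha\le1}\log\sum_xP_k(x)^{1-\alpha}P_l(x)^{\alpha}.
\]
Fixing $\alpha=1/2$ gives the exponent $I^\star/2$ of \citet{lyugu}, so $D^\star\ge I^\star/2$. The same choice gives $D_{kl}\ge\|d_{kl}\|^2/2$.

\section{Two-stage Clustering Algorithm}\label{sec:method}

\subsection{Moments of Distinct Items}

Suppose that we want the span of the tensors $a_\nu^{\otimes h}$, where the vectors $a_\nu$ have weights $w_\nu$. For Gaussian data one can estimate $\sum_\nu w_\nu a_\nu^{\otimes2h}$. This is a positive semidefinite matrix whose range is the desired span, so no component can be cancelled by the others. An LCM provides only $\sum_\nu w_\nu(a_\nu^{\otimes 2h})^\circ$, which can vanish even when the classes are far apart.

Our remedy is to use $m$ factors in place of two. We show that if $a$ has spread $s$, then for the even values of $m$ considered below and every unit tensor $v$,
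\[
\ip{(a^{\otimes hm})^\circ}{v^{\otimes m}}
\ \ge\ \big(\tfrac12\ip{v}{a^{\otimes h}}\big)^m-\big(s^{-c}\|a\|^h\big)^m .
\]
The defect is raised to the power $m$. It thus falls below the weight of a single class when $m$ is a large multiple of $\log K/\log s$.

\subsection{Multiscale Spectral Initialization}

The algorithm is given an upper bound $\kappa$ on $1/\min_kp_k$, a lower bound $s$ on the spread, and a resolution $\rho$. It sets
\begin{gather*}
t=\lfloor10^{-4}\log s\rfloor,\qquad m=2\lceil10(\log\kappa)/t\rceil,\qquad n=mt,\qquad\tau=e^{-100n},\\
\delta=1/(10^3\log J),\qquad M_1=\lceil\kappa^4/\delta\rceil,\qquad M_2=\lceil\kappa^8J/\rho^2\rceil .
\end{gather*}
The items are split once into two sets $A$ and $B$. A \emph{coloring} $\sigma$ gives each $j\in B$ an independent uniform color $\sigma_j\in[n]$, as in the color-coding method of \citet{ayz}. For $y\in\RR^B$ and $b\in[n]$, define $y^{(b)}\in\RR^B$ by
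\[
y_j^{(b)}=n\,y_j\,\II\{\sigma_j=b\}.
\]

A list $\calC\subset\RR^J$ is an \emph{$r$-cover} if $|\calC|\le K$ and every $\theta_k$ is within distance $r$ of $\calC$. Let $c(R)$ minimize $\|(R-c)_A\|$ over $c\in\calC$. For two independent subjects $R,R'$ and an independent coloring, put
\begin{gather*}
\Phi=\II\{\|(c(R)-c(R'))_A\|\le8r\},\qquad Y=\frac{(R-R')_B}{32r},\\
T_h=\EE\big[\Phi\,Y^{(1)}\otimes\cdots\otimes Y^{(hm)}\big],\qquad h\in[t].
\end{gather*}
The filter $\Phi$ uses the items in $A$ to discard pairs from distant classes. The tensors use the items in $B$. Algorithm~\ref{alg:halve} turns an $r$-cover into an $r/2$-cover, and Algorithm~\ref{alg:init} iterates it. Every step uses fresh subjects.

\begin{algorithm}[htb]
\small
\caption{One halving step}\label{alg:halve}
\KwData{An $r$-cover $\calC$ and the item sets $A,B$}
\KwResult{An $r/2$-cover}
For $h=1,\dots,t$: let $W_1=\RR^B$, or $W_h=V_{h-1}\otimes V_1$ if $h\ge2$. Compute the estimate $\hat T_h\in W_h^{\otimes m}$ of $\Pi_{W_h}^{\otimes m}T_h$ given by Lemma~\ref{lem:est}. View it as a matrix on $W_h\times W_h^{\otimes(m-1)}$, and let $V_h\subset W_h$ be spanned by its left singular vectors with singular value above $\tau$.\\
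Let $S=\Pi_{V_t}^{\otimes m}\hat T_t$. To test a pair $(R,R')$, draw a fresh coloring and $G\sim N(0,I_B)$, and set $\tilde Y=Y+G/(32r)$ and $F=\ip{S}{\tilde Y^{(1)}\otimes\cdots\otimes\tilde Y^{(n)}}$. Accept the pair if $\Phi=1$ and $|F|\le e^{-27n}$.\\
Draw $M_1$ subjects, called anchors. Test each anchor against its own set of $M_2$ further subjects, and record the average of those accepted (zero if there are none).\\
Call an average popular if at least $M_1/(2\kappa)$ averages lie within $r/10$ of it. Return a maximal set of popular averages whose pairwise distances exceed $3r/10$.
\end{algorithm}

\begin{algorithm}[htb]
\small
\caption{Initialization}\label{alg:init}
\KwData{The responses and the numbers $\kappa,s,\rho$}
\KwResult{A list of estimated parameter vectors}
Put each item in $A$ or $B$ by an independent fair coin.\\
Start from $\calC=\{0\}$ and the smallest $r=2^i\rho\ge\sqrt J$ with $i$ an integer. Apply Algorithm~\ref{alg:halve} at the radii $r,r/2,\dots,\rho$.\\
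Assign $M_2$ subjects to their nearest element of the last list, using all items, and average each group.\\
Repeat lines 1--3 on as many disjoint batches of subjects as possible. Return a list that can be matched one-to-one, within distance $2\rho/(3\kappa)$, with more than half of the lists.
\end{algorithm}

A run is abandoned if some $V_h$ has dimension above $e^{202n}$. Each $V_h$ with $h\ge2$ is stored by its coordinates in $V_{h-1}\otimes V_1$, so a tensor of order $n$ is never written out.

\subsection{Likelihood Refinement}

Split the subjects into two halves and run Algorithm~\ref{alg:init} on each. Clip the estimates to the interval $[c_\theta,1-c_\theta]$ of Assumption~\ref{as:dense} below, and match the two lists by nearest neighbors. Then give each subject the label
\begin{equation}\label{eq:assign}
\hat z_i=\arg\max_k\sum_{j=1}^J\big\{R_{i,j}\log\hat\theta_{j,k}+(1-R_{i,j})\log(1-\hat\theta_{j,k})\big\},
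\end{equation}
where $\hat\theta$ comes from the half that does not contain subject $i$.

\section{Theoretical Guarantees}\label{sec:theory}

Below, $\kappa_0,C_1,C_2$ are sufficiently large universal constants.

\begin{assumption}\label{as:weight}
$\min_kp_k\ge1/\kappa$, where $\kappa\ge\kappa_0$.
\end{assumption}
\begin{assumption}\label{as:spread}
$s(\Theta)\ge s$, where $\log^{10}\kappa\le s\le\kappa$.
\end{assumption}
\begin{assumption}\label{as:dense}
All $\theta_{j,k}$ lie in $[c_\theta,1-c_\theta]$ for a known constant $c_\theta>0$.
\end{assumption}

Assumption~\ref{as:weight} implies $K\le\kappa$, and for classes of comparable size one can take $\kappa$ of order $K$. The restriction $s\le\kappa$ loses nothing, because $s$ is only a lower bound. Assumption~\ref{as:dense} is needed only for the likelihood stage. We write
\[
\mu=\frac{\log\kappa}{\log s}\ \ge1,\qquad N_0=\kappa^{C_2\mu}\,\frac{J\log^2J}{\rho^2}.
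\]

\subsection{Theoretical Guarantee of the Initialization}

\begin{theorem}\label{thm:init}
Suppose that Assumptions~\ref{as:weight} and \ref{as:spread} hold, that $C_1\sqrt{\log\kappa}\le\rho\le\Delta/20$, and that $N\ge N_0$. Algorithm~\ref{alg:init} runs in time $N^2(J\kappa)^{O(\mu)}$. With probability at least $1-e^{-N/N_0}$, it returns exactly $K$ vectors, and after relabeling
\[
\max_k\|\hat\theta_k-\theta_k\|\le\rho/\kappa .
\]
\end{theorem}

There is no condition on the rank or the singular values of $\Theta$, so $K$ may exceed $J$. The largest distance between classes is unrestricted, and the number of classes is an output. The proof uses only that the responses are conditionally independent and lie in $[0,1]$. The theorem therefore also holds for ordinal or continuous item scores with unknown class-specific distributions.

\subsection{Theoretical Guarantee of the Two-stage Method}

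\begin{theorem}\label{thm:main}
Suppose that the conditions of Theorem~\ref{thm:init} and Assumption~\ref{as:dense} hold, with $N\ge3N_0$. There is an event $\mathcal E$ of probability at least $1-2e^{-N/(3N_0)}$ such that the estimator \eqref{eq:assign} satisfies
\[
\EE\big[\ell(\hat z,z^\star)\,\II_{\mathcal E}\big]\le K\exp\Big(-D^\star+C_\theta\frac\rho\kappa\sqrt{D^\star}\Big),
\]
where $C_\theta$ depends only on $c_\theta$.
\end{theorem}

\begin{corollary}\label{cor:poly}
Fix $\epsilon\in(0,1]$ and $c\ge1$. There is a constant $C=C(\epsilon,c)$ with the following property. Consider a sequence of models that satisfy Assumption~\ref{as:dense}, $\min_kp_k\ge K^{-c}$, $s(\Theta)\ge K^\epsilon$ and
\[
\frac{\Delta^2}{\log K+K^CJ(\log J)^3/N}\to\infty .
\]
With tuning parameters that depend only on $N,J,K,\epsilon,c$, the estimator \eqref{eq:assign} is computed in time polynomial in $N,J,K$. With probability $1-o(1)$,
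\[
\ell(\hat z,z^\star)\le\exp\{-(1-o(1))D^\star\}\le\exp\{-(1-o(1))I^\star/2\}.
\]
\end{corollary}

\subsection{Fundamental Statistical and Computational Limits}

The exponent $D^\star$ is that of the oracle, at every value of the parameter.

\begin{proposition}\label{prop:bayes}
Under Assumptions~\ref{as:weight} and \ref{as:dense}, every classifier, including one that knows $\Theta$ and $p$, errs with probability at least $\kappa^{-1}\exp(-D^\star-C_\theta\sqrt{D^\star})$.
\end{proposition}

We next consider the separation and the running time. A \emph{statistical query} (SQ) algorithm \citep{kearns} adaptively chooses functions $\phi:\{0,1\}^J\to[-1,1]$. For each one it receives a number within a tolerance $\varepsilon$ of $\EE\phi(R)$, and at the end it outputs a classifier $\psi:\{0,1\}^J\to[K]$. The number of queries stands for the running time, and $\varepsilon^{-2}$ stands for the sample size. The \emph{accuracy} of $\psi$ is $\max_\pi\PP\{\psi(R)=\pi(z^\star)\}$.

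\begin{theorem}\label{thm:lower}
Let $K\ge4$ be a power of two, let $s\ge4\log K$ be an integer, and let $0<\lambda\le s/4$ and $J\ge(8sKe^{4\lambda})^2$. There is a family of LCMs with $p_k=1/K$, $\theta_{j,k}\in[1/4,3/4]$, $\lambda\le\Delta^2\le4\lambda$ and $s\le s(\Theta)\le4s$ for which the following hold.
\begin{enumerate}
\item[(a)] In each model of the family, every classifier has accuracy at most $e^{2\lambda}/\sqrt K$.
\item[(b)] Suppose that a possibly randomized SQ algorithm makes $Q$ queries of tolerance $\varepsilon$, where
\[
Q/\varepsilon^2\le J^{\log K/(4\log(5s))}.
\]
Then for some model of the family and some valid answers, its expected accuracy is at most $3/K$.
\end{enumerate}
\end{theorem}

Part (a) with $\lambda=(\log K)/8$ shows that $\Delta^2\gtrsim\log K$ is necessary, however large the spread is.

For part (b), take $K$ large, $\lambda=400C_1^2\log K$ and $\log^{10}K\le s\le K$. Then $J$ can be a fixed power of $K$, and the family satisfies the conditions of Theorem~\ref{thm:main} with $\kappa=K$. The exponents in the upper and lower bounds are both of order $\log K/\log s$. In particular, our algorithm is polynomial when $s\ge K^\epsilon$, while no SQ algorithm is polynomial when $s=K^{o(1)}$.

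\subsection{Comparison with Earlier Guarantees}

Besides a singular value condition, \citet{lyugu} require $\Delta^2\gg K^2(1+J/N)$ and $\Delta^2\gg JK^{3/2}\sqrt{\log N/N}$. Corollary~\ref{cor:poly} lowers the term $K^2$ to the optimal order $\log K$ and removes the singular value condition. Up to logarithmic factors, it also replaces $J/\sqrt N$ by $J/N$. In return, it has a larger power of $K$ in front of $J/N$, and it needs the spread condition. That condition is automatic under their assumptions, since $s(\Theta)\ge\Delta^2$.

The hard models of Theorem~\ref{thm:lower} come from a linear code. \citet{cv} used dual BCH codes to build Bernoulli mixtures with uninformative low-order moments. They showed that at polylogarithmic separation, low-degree polynomials need about $K^2J^{3/2}$ subjects. We hide a short code among many uninformative items and apply the orthogonality argument of \citet{blum}, which gives a superpolynomial bound. A related SQ bound for Gaussian mixtures with unknown covariance is due to \citet{dkpz}.

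\section{Discussion}\label{sec:disc}

In an LCM with many classes, the separation determines whether accurate recovery is possible, and the spread determines its computational cost. A separation of order $\sqrt{\log K}$ is enough for a polynomial-time algorithm once the signal is shared by $K^\epsilon$ items.

The results have limits. Our constants are far too large for practical use, and we report no experiments. The computational lower bound applies to SQ algorithms only. The upper bound leaves out spreads below $\log^{10}\kappa$, and it assumes independent labels rather than the fixed labels of \citet{lyugu}. Also, a few very strong items can make $s(\Theta)$ small. We do not know whether it is enough that the separation survives the deletion of any $K^\epsilon$ items. The sharp constant in front of $\log K$ and the best power of $K$ in the sample size are open as well.

\appendix
\section{Proofs of Main Results}

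\subsection{Proof of Theorem~\ref{thm:init}}

For large $\kappa_0$ and $C_1$, we have $t\ge2$, $m\lesssim\mu$ and, for every $r\ge\rho$,
\begin{equation}\label{eq:par}
20\log\kappa\le n\le21\log\kappa,\qquad \frac n{r^2}\le e^{-60},\qquad\frac{32n^4}{\sqrt s}\le\eta^2,\quad\text{where }\eta=e^{-400t}.
\end{equation}
The last inequality holds because $n\le21s^{1/10}$ and $\eta^2\ge s^{-0.08}$. Note that $\eta^m=e^{-400n}$, that $e^{-n}\le\kappa^{-20}$, and that $J\ge\max(s,\rho^2)$.

We use four lemmas, which are proved in Appendix~\ref{app:lem}.

\begin{lemma}\label{lem:basic}
(a) Let $R\sim P_k$ and $H\subset[J]$. If $u=\|(c-\theta_k)_H\|\ge4\|(c'-\theta_k)_H\|$, then
\[
\PP\{\|(R-c)_H\|\le\|(R-c')_H\|\}\le e^{-u^2/4}.
\]
(b) Suppose that a randomized rule accepts a subject of class $l$ with probability $\gamma_l$, and that $\gamma=\sum_lp_l\gamma_l\ge1/(2\kappa)$. Put $q_l=p_l\gamma_l/\gamma$. With probability at least $1-5\kappa^{-3}$, the distance from $\theta_k$ to the average of the accepted subjects among $M_2$ is at most
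\[
\rho\kappa^{-2}+\sum_{l:\gamma_l>0}q_l\Big(\|d_{kl}\|+\sqrt{\log(1/\gamma_l)}\Big).
\]
\end{lemma}

\begin{lemma}\label{lem:mom}
Let $h\le n$ and $v\in(\RR^B)^{\otimes h}$.

(a) Let $Y$ be independent of the coloring, with independent coordinates, mean $a$ and $n\max_j\EE Y_j^2\le\beta^2$. Then
\[
\EE\bigotimes_{b\le h}Y^{(b)}=(a^{\otimes h})^\circ,\qquad
\EE\Big\langle v,\bigotimes_{b\le h}Y^{(b)}\Big\rangle^2\le\|v\|^2(\|a\|^2+\beta^2)^h .
\]

(b) Let $\|a\|_4^2\le4\|a\|^2/\sqrt s$, and put $U=\bigotimes_{b\le h}a^{(b)}$ and $u=a^{\otimes h}$. Then
\[
\|\ip v{U-u}\|_{L^m}\le\eta\|v\|\|u\|.
\]

(c) Let $U',u'$ be defined in the same way from another such vector and an independent coloring. For every orthogonal projection $\Pi$,
\[
\|\ip{\Pi U'}U-\ip{\Pi u'}u\|_{L^m}\le3\eta\|u\|\|u'\|.
\]
\end{lemma}

\begin{lemma}\label{lem:est}
Suppose that \eqref{eq:M} below holds and that $\dim V_{h'}\le e^{202n}$ for all $h'<h$. From $\kappa^{O(m)}(J/\rho^2)\log J$ pairs of subjects, one can compute in time $(J\kappa)^{O(m)}$ a tensor $\hat T_h\in W_h^{\otimes m}$ such that $\|\hat T_h-\Pi_{W_h}^{\otimes m}T_h\|\le\tau$ with probability at least $1-\delta/t$.
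\end{lemma}

\begin{lemma}\label{lem:ball}
If $g$ is standard normal and $\xi$ is independent of $g$ with $\EE|\xi|\le1$, then $\EE|1+x(\xi+g)|^{-1/2}\le e^2$ for every real $x$.
\end{lemma}

We also use the following inequality, valid for even $m$ and real $x,y_1,\dots,y_m$:
\begin{equation}\label{eq:elem}
\prod_{i=1}^my_i\ \ge\ (x/2)^m-\sum_{i=1}^m(4|y_i-x|)^m .
\end{equation}
To prove it, let $e=\max_i|y_i-x|$. If $e\le|x|/2$, the product is at least $(x/2)^m$. Otherwise the product is at least $-(3e)^m$ and $(x/2)^m\le e^m$, which suffices because $3^m+1\le4^m$.

\paragraph{Splitting the items.}
By Hoeffding's inequality, $\|(d_{kl})_A\|^2$ differs from $\|d_{kl}\|^2/2$ by more than $\|d_{kl}\|^2/4$ with probability at most $2e^{-s/8}$. So with probability at least $0.99$, every $d=d_{kl}$ satisfies
\begin{equation}\label{eq:split}
\min(\|d_A\|,\|d_B\|)\ge\|d\|/2,\qquad\text{and hence}\qquad\|d_B\|_4^2\le4\|d_B\|^2/\sqrt s .
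\end{equation}
We fix such a split, a radius $r\ge\rho$ and an $r$-cover $\calC$. The next four steps show that Algorithm~\ref{alg:halve} returns an $r/2$-cover with probability at least $1-2\delta$.

\paragraph{The filter.}
For an ordered pair of classes $\nu=(k,l)$, with $k=l$ allowed, let $\phi_\nu$ be the conditional probability that $\Phi=1$. Put
\[
w_\nu=p_kp_l\phi_\nu,\qquad a_\nu=(d_{kl})_B/(32r).
\]
Given the classes, $\Phi$ and $Y$ are independent. Lemma~\ref{lem:mom}(a) therefore gives
\begin{equation}\label{eq:T}
T_h=\sum_\nu w_\nu(a_\nu^{\otimes hm})^\circ=\sum_\nu w_\nu\,\EE[U_{\nu,1}\otimes\cdots\otimes U_{\nu,m}],
\end{equation}
where $U_{\nu,i}$ is the tensor product of the $a_\nu^{(b)}$ over the $i$-th group of $h$ colors.

By Lemma~\ref{lem:basic}(a), a subject of class $k$ has $\|(c(R)-\theta_k)_A\|\ge u$ with probability at most $\kappa e^{-u^2/4}$, for every $u\ge4r$. Hence $\phi_{(k,k)}\ge1-2\kappa e^{-4r^2}$.

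Now suppose that $x=\|d_{kl}\|/(32r)\ge1$. Then $\|(d_{kl})_A\|\ge16rx$, so $\Phi=1$ forces one of the two subjects to have a deviation of at least $4rx$. Thus
\begin{equation}\label{eq:far}
\phi_\nu\le2\kappa e^{-4r^2x^2}.
\end{equation}
For such a pair, $\phi_\nu(1+\|a_\nu\|^2)^n\le\phi_\nu e^{nx^2}\le1$. All other pairs have $\|a_\nu\|\le1$. It follows that
\begin{equation}\label{eq:M}
\sum_\nu w_\nu(1+\|a_\nu\|^2)^y\le2^y+1\le3^y\qquad\text{for all real }y\in[1,n].
\end{equation}
In particular, $\|T_h\|\le\sum_\nu w_\nu\|a_\nu\|^{hm}\le3^{n/2}$ for $h\le t$.

Call $\nu=(k,l)$ a \emph{target} if $\|d_{kl}\|\ge r/40$ and $\phi_\nu\ge\kappa^{-10}$. By \eqref{eq:split} and \eqref{eq:far}, a target satisfies
\[
w_\nu\ge\kappa^{-12},\qquad e^{-8}\le\|a_\nu\|\le1 .
\]

\paragraph{The subspaces.}
If $\hat T_h$ has error at most $\tau$, then $\|\hat T_h\|\le e^n$, and so $\dim V_h\le\|\hat T_h\|^2/\tau^2\le e^{202n}$. By Lemma~\ref{lem:est} and induction, all $t$ estimates have error at most $\tau$ with probability at least $1-\delta$. We condition on such estimates.

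Let $v\in W_h$ be a unit tensor orthogonal to $V_h$. The definition of $V_h$ gives $|\ip{\hat T_h}{v^{\otimes m}}|\le\tau$, so $\ip{T_h}{v^{\otimes m}}\le2\tau$. For a lower bound, apply \eqref{eq:elem} in \eqref{eq:T} with $y_i=\ip v{U_{\nu,i}}$ and $x=\ip v{a_\nu^{\otimes h}}$. Lemma~\ref{lem:mom}(b) yields
\[
\ip{T_h}{v^{\otimes m}}\ge\sum_\nu w_\nu\big(\tfrac12\ip v{a_\nu^{\otimes h}}\big)^m-m(4\eta)^m3^{n/2}.
\]
The subtracted term is at most $\tau$, and every term of the sum is nonnegative. Hence every target satisfies
\[
|\ip v{a_\nu^{\otimes h}}|\le2(3\kappa^{12}\tau)^{1/m}\le e^{-98t}\le e^{-90t}\|a_\nu\|^h .
\]
Let $\epsilon_h$ be the distance from $a_\nu^{\otimes h}$ to $V_h$, divided by $\|a_\nu\|^h$. The last display gives $\epsilon_1\le e^{-90t}$. For $h\ge2$, the relative distance from $a_\nu^{\otimes h}$ to $W_h$ is at most $\epsilon_{h-1}+\epsilon_1$, so $\epsilon_h\le\epsilon_{h-1}+2e^{-90t}$. Thus $\epsilon_t\le1/2$. Writing $\Pi=\Pi_{V_t}$, we conclude that
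\begin{equation}\label{eq:kept}
\|\Pi a_\nu^{\otimes t}\|^2\ge\tfrac34e^{-16t}\qquad\text{for every target }\nu .
\end{equation}
We also have $\|S\|\le e^n$ and $\|S-\Pi^{\otimes m}T_t\|\le\tau$.

\paragraph{The pair test.}
If both subjects are in the same class, then $\EE\tilde Y=0$ and $n\EE\tilde Y_j^2\le e^{-60}$. Lemma~\ref{lem:mom}(a) gives $\EE F^2\le e^{-58n}$. So $|F|>e^{-27n}$ has probability at most $e^{-n}$.

Suppose next that the two classes form a target $\nu_0$. Put $a=a_{\nu_0}$ and $u=a^{\otimes t}$. Let $\sigma$ be the coloring of the test, and let $U_i$ be the product of the $a^{(b)}$ over the $i$-th group of $t$ colors. We first bound
\[
F_0=\EE[F\mid\sigma]=\ip S{U_1\otimes\cdots\otimes U_m}
\]
from below. Write \eqref{eq:T} with an independent coloring, marked by primes. Applying \eqref{eq:elem} with $x_\nu=\ip{\Pi a_\nu^{\otimes t}}u$ gives
\[
\ip{\Pi^{\otimes m}T_t}{U_1\otimes\cdots\otimes U_m}
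=\sum_\nu w_\nu\,\EE'\prod_{i=1}^m\ip{\Pi U'_{\nu,i}}{U_i}
\ge\sum_\nu w_\nu(x_\nu/2)^m-\Xi .
\]
Here $\Xi\ge0$ depends on $\sigma$, and Lemma~\ref{lem:mom}(c) gives $\EE\Xi\le m(12\eta)^m3^{n/2}\le e^{-390n}$. By \eqref{eq:kept}, the term $\nu=\nu_0$ of the last sum is at least $\kappa^{-12}(3/8)^me^{-16n}\ge e^{-20n}$.

By Lemma~\ref{lem:mom}(a), the contribution of $S-\Pi^{\otimes m}T_t$ to $F_0$ has second moment at most $2^n\tau^2$. Markov's inequality shows that, with probability at least $1-e^{-n}$, both this contribution and $\Xi$ are at most $e^{-22n}$ in absolute value. On that event, $F_0\ge e^{-21n}$.

Fix such a $\sigma$. The vectors $\tilde Y^{(b)}$ then involve disjoint sets of items and are independent. Define
\[
F_b=\ip S{\tilde Y^{(1)}\otimes\cdots\otimes\tilde Y^{(b)}\otimes a^{(b+1)}\otimes\cdots\otimes a^{(n)}},
\]
so that $F_n=F$. Given the first $b-1$ vectors, $F_b-F_{b-1}$ is a linear form in the centered variables $R_j-R'_j-\EE(R_j-R_j')+G_j$ with $\sigma_j=b$. Hence
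\[
F_b/F_{b-1}=1+x(\xi+g),
\]
where $x$ is fixed, $g$ is standard normal, and $\xi$ is independent of $g$ with $\EE\xi^2\le1/2$. In particular, $F_b\ne0$ almost surely. Applying Lemma~\ref{lem:ball} $n$ times gives $\EE[\,|F/F_0|^{-1/2}\mid\sigma]\le e^{2n}$. So $|F|\le e^{-6n}F_0$ has conditional probability at most $e^{-n}$. Altogether, a target is accepted with probability at most $2e^{-n}$.

Let $\alpha_{kl}$ be the probability of accepting a pair from classes $k$ and $l$. We have shown that
\begin{equation}\label{eq:test}
\alpha_{kk}\ge1-\kappa^{-10},\qquad
\alpha_{kl}\|d_{kl}\|\le32r\kappa^{-10}\quad\text{whenever }\|d_{kl}\|\ge r/40 .
\end{equation}
Indeed, if $\|d_{kl}\|\ge32r$, the second bound follows from \eqref{eq:far}. Otherwise the pair is either a target or has $\phi_\nu<\kappa^{-10}$.

\paragraph{The new cover.}
Take an anchor of class $k$, and let $\gamma_l$ be the probability, given the anchor, that a subject of class $l$ is accepted with it. By \eqref{eq:test} and Markov's inequality, with probability at least $1-\kappa^{-2}$,
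\[
\gamma_k\ge\tfrac12,\qquad\sum_{l:\|d_{kl}\|\ge r/40}p_l\gamma_l\|d_{kl}\|\le r\kappa^{-3}.
\]
Then Lemma~\ref{lem:basic}(b) applies. Jensen's inequality gives $\sum_lq_l\sqrt{\log(1/\gamma_l)}\le\sqrt{\log(1/\gamma)}$. So with probability at least $1-2\kappa^{-2}$, the distance from the anchor's average to $\theta_k$ is at most
\[
\rho\kappa^{-2}+r/40+2r\kappa^{-2}+\sqrt{\log(2\kappa)}\le r/20 .
\]
Call an average \emph{good} if it is within $r/20$ of the parameter vector of its anchor.

The $M_1$ trials are independent. By Chebyshev's inequality, with probability at least $1-8\kappa^3/M_1\ge1-\delta$, each class has at least $M_1/(2\kappa)$ good averages, and fewer than $M_1/(2\kappa)$ averages are not good. On this event every good average is popular. Every popular average is within $r/10$ of a good one, and so within $3r/20$ of some $\theta_k$. Two returned points cannot be that close to the same $\theta_k$, so at most $K$ points are returned. By maximality, each $\theta_k$ is within $r/20+3r/10<r/2$ of a returned point. The output is an $r/2$-cover.

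\paragraph{Conclusion.}
The initial list is a cover, and there are at most $\log J$ radii. So with probability at least $0.98$, line 2 of Algorithm~\ref{alg:init} ends with a $\rho/2$-cover. Since $\Delta\ge20\rho$, this cover has exactly one point $c_k$ near each $\theta_k$.

Consider the rule that accepts a subject when $c_k$ is its nearest point. Lemma~\ref{lem:basic}(a) gives $\gamma_l\le e^{-\|d_{kl}\|^2/16}$ for $l\ne k$, and $\gamma_k\ge1-\kappa e^{-\Delta^2/16}$. The sum in Lemma~\ref{lem:basic}(b) is therefore at most
\[
\sqrt{\log(1/\gamma_k)}+2\kappa\max_{l\ne k}\big(\gamma_l\|d_{kl}\|+\sqrt{\gamma_l}\big)\le\kappa^{-2}.
\]
By a union bound over $k$, one run of lines 1--3 returns $K$ vectors with errors at most $\rho/(3\kappa)$ with probability at least $3/4$.

One run uses $N_1=\kappa^{O(m)}(J/\rho^2)\log^2J$ subjects and takes time $(J\kappa)^{O(m)}$. Choose $C_2$ so that $N_0\ge16N_1$. There are at least $N/(2N_1)$ runs. By Hoeffding's inequality, more than half of them succeed with probability at least $1-e^{-N/N_0}$. In that case every successful list qualifies in line 4. Every list that qualifies is matched with a successful one, and so has errors at most $\rho/\kappa$. Line 4 solves at most $N^2$ bipartite matching problems, which gives the stated running time. \qed

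\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:poly}}

Let $\mathcal E$ be the event that the conclusion of Theorem~\ref{thm:init} holds on both halves. Each half has at least $N/3$ subjects, which gives the stated probability. Clipping does not increase the errors, and on $\mathcal E$ the two lists are matched correctly.

Fix a subject of class $k$, and condition on estimates from the other half whose errors $e_l=\hat\theta_l-\theta_l$ have norm at most $\rho/\kappa$. Fix $l\ne k$, let $\alpha$ attain $D_{kl}$, and define
\[
f(x,y,y')=\log\Big\{x\Big(\frac{y'}y\Big)^\alpha+(1-x)\Big(\frac{1-y'}{1-y}\Big)^\alpha\Big\}.
\]
By Markov's inequality, class $l$ scores at least as high as class $k$ in \eqref{eq:assign} with probability at most $\exp\sum_jf(\theta_{j,k},\hat\theta_{j,k},\hat\theta_{j,l})$. With the true parameters in place of the estimates, the sum equals $-D_{kl}$.

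The second derivatives of $f$ are bounded on $[c_\theta,1-c_\theta]^3$, uniformly in $\alpha$. Its gradient in $(y,y')$ vanishes when $x=y=y'$. So using the estimates changes the $j$-th term by at most a constant times
\[
\big(|(d_{kl})_j|+|e_{j,k}|+|e_{j,l}|\big)\big(|e_{j,k}|+|e_{j,l}|\big).
\]
By the Cauchy--Schwarz inequality and $\rho\le\|d_{kl}\|\le\sqrt{2D_{kl}}$, the total change is at most $b\sqrt{D_{kl}}$, where $b=C_\theta\rho/\kappa$. The function $x\mapsto\min(1,e^{-x+b\sqrt x})$ is nonincreasing. A union bound over $l$ now proves the theorem.

For the corollary, choose a constant $\kappa_1\ge\kappa_0$ such that $x^{\epsilon/c}\ge\log^{10}x$ for all $x\ge\kappa_1$. Take $\kappa=\max(K^c,\kappa_1)$ and $s=\kappa^{\epsilon/c}$, so that $\mu=c/\epsilon$. Assumption~\ref{as:spread} holds eventually, because $s(\Theta)\ge\max(K^\epsilon,\Delta^2)$ and $\Delta\to\infty$. Take
\[
\rho^2=\max\{C_1^2\log\kappa,\ \kappa^{C_2\mu}J(\log J)^3/N\}.
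\]
For $C$ large enough, $\rho=o(\Delta)$. Moreover $N/N_0\ge\log J\to\infty$ and $\log K=o(D^\star)$. The claim follows from Theorem~\ref{thm:main} and Markov's inequality. \qed

\subsection{Proof of Proposition~\ref{prop:bayes}}

Choose $k,l$ with $D_{kl}=D^\star$. Any classifier errs with probability at least $\kappa^{-1}\sum_x\min\{P_k(x),P_l(x)\}$. If $P_k=P_l$ there is nothing more to prove. Otherwise the optimal $\alpha$ lies in $(0,1)$. Let $P_\alpha$ be the product law proportional to $P_k^{1-\alpha}P_l^\alpha$, and let $Z=\log(P_l/P_k)$. Under $P_\alpha$, the variable $Z$ has mean zero by the optimality of $\alpha$. Its variance is at most a constant times $\|d_{kl}\|^2\le2D^\star$, by independence and Assumption~\ref{as:dense}. Jensen's inequality gives
\[
\sum_x\min\{P_k(x),P_l(x)\}=e^{-D^\star}\EE_\alpha\min\{e^{-\alpha Z},e^{(1-\alpha)Z}\}\ge e^{-D^\star-\EE_\alpha|Z|}\ge e^{-D^\star-C_\theta\sqrt{D^\star}}.
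\]
This proves the proposition. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

\paragraph{The models.}
Identify the classes with the elements of $\FF_2^{\log_2K}$, and put $g=\lfloor\log K/(2\log(5s))\rfloor$. There are vectors $y_1,\dots,y_{4s}$ in this space such that
\begin{enumerate}
\item[(i)] every $x\ne0$ has $\ip x{y_i}=1$ for at least $s$ indices $i$;
\item[(ii)] no nonempty set of at most $g$ of the $y_i$ sums to zero.
\end{enumerate}
Indeed, independent uniform vectors violate (i) with probability at most $Ke^{-s/2}\le1/4$. They violate (ii) with probability at most $(5s)^g/K\le1/2$.

Choose a prime $q\in[J/(8s),J/(4s)]$. Then $q\ge\sqrt JKe^{4\lambda}\ge4s>g$. Index $4sq$ of the items by $[4s]\times\FF_q$. For each of the $q^{g+1}$ polynomials $f$ over $\FF_q$ of degree at most $g$, let $H_f=\{(i,f(i)):i\in[4s]\}$. Two of these sets share at most $g$ items, and each item belongs to at most a fraction $1/q$ of them.

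Put $\beta=\sqrt{\lambda/(4s)}\le1/4$. In model $f$, class $x$ has parameter $\frac12+\beta(-1)^{\ip x{y_i}}$ on item $(i,f(i))$, and parameter $\frac12$ on all items outside $H_f$. By (i), two classes differ by $2\beta$ on between $s$ and $4s$ items and agree elsewhere. This gives the stated bounds on $\Delta^2$ and $s(\Theta)$.

Let $P_0$ be the uniform law on $\{0,1\}^J$. All norms and inner products below are in $L^2(P_0)$. The density $L_{f,x}$ of class $x$ with respect to $P_0$ satisfies
\[
\|L_{f,x}\|^2=(1+4\beta^2)^{4s}\le e^{4\lambda}.
\]

\paragraph{Part (a).}
By the Cauchy--Schwarz inequality, the accuracy of $\psi$ is at most
\[
K^{-1}e^{2\lambda}\sum_k\sqrt{P_0(\psi=k)}\le e^{2\lambda}/\sqrt K.
\]

\paragraph{Part (b).}
Let $L_f=K^{-1}\sum_xL_{f,x}$. By (ii), the Walsh expansion of $L_f-1$ involves only subsets of $H_f$ with more than $g$ elements. The functions $L_f-1$ are therefore pairwise orthogonal, and their squared norms are at most $e^{4\lambda}$. By Bessel's inequality, a query $\phi$ has $|\ip\phi{L_f-1}|>\varepsilon$ for at most $e^{4\lambda}/\varepsilon^2$ polynomials $f$.

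Answer each query by its expectation under $P_0$ whenever that answer is valid, and truthfully otherwise. Fix the internal randomness of the algorithm, and let $\psi$ be its output when all answers come from $P_0$. The fraction of polynomials $f$ for which the output is not $\psi$ is at most
\[
\frac{Qe^{4\lambda}}{\varepsilon^2q^{g+1}}\le\frac{Q}{\varepsilon^2KJ^{(g+1)/2}}\le\frac1K .
\]

It remains to bound the accuracy of this fixed $\psi$. Let $v_{f,k}$ be the norm of the projection of $\II\{\psi=k\}$ onto the Walsh functions of the nonempty subsets of $H_f$. A nonempty set lies in at most a fraction $1/q$ of the $H_f$. So by Parseval's identity, the average of $\sum_kv_{f,k}^2$ over $f$ is at most $1/q$. In model $f$, any class receives the label $k$ with probability at most $P_0(\psi=k)+e^{2\lambda}v_{f,k}$. The accuracy of $\psi$ in that model is thus at most
\[
\frac1K+e^{2\lambda}\Big(\frac1K\sum_kv_{f,k}^2\Big)^{1/2}.
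\]
The average of this bound over $f$ is at most $1/K+e^{2\lambda}/\sqrt{qK}\le2/K$. Hence the accuracy of the algorithm, averaged over $f$ and its internal randomness, is at most $3/K$. \qed

\section{Proofs of Lemmas}\label{app:lem}

\subsection{Proof of Lemma~\ref{lem:basic}}

(a) Restrict all vectors to $H$, and put $u'=\|c'-\theta_k\|$. The event implies $2\ip{R-\theta_k}{c-c'}\ge u^2-u'^2$. Since $\|c-c'\|\le u+u'$, the component of $R-\theta_k$ along a fixed unit vector is then at least $(u-u')/2\ge3u/8$. By Hoeffding's inequality, this has probability at most $e^{-9u^2/32}$.

(b) Let $R\sim P_l$, let $v$ be a unit vector, and let $x>0$. Jensen's inequality and Hoeffding's lemma give
\[
\exp\big(x\,\EE[\ip v{R-\theta_l}\mid\text{accepted}]\big)\le e^{x^2/8}/\gamma_l .
\]
Optimizing over $x$ shows that acceptance moves the mean of class $l$ by at most $\sqrt{\log(1/\gamma_l)}$. An accepted subject has class $l$ with probability $q_l$, so the sum in the lemma bounds the bias.

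By Chebyshev's inequality, at least $M_2/(4\kappa)$ subjects are accepted, except with probability $8\kappa/M_2\le\kappa^{-3}$. Given such a number, their average has mean squared distance at most $4\kappa J/M_2\le4\rho^2\kappa^{-7}$ from its expectation. Markov's inequality completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:mom}}

We use the following inequality of \citet[Proposition 2.1]{rio}. If $q\ge2$, $X,X'\in L^q$ and $\EE[X'\mid X]=0$, then $\|X+X'\|_{L^q}^2\le\|X\|_{L^q}^2+(q-1)\|X'\|_{L^q}^2$.

Let $\xi_j=(\xi_{b,j})_{b\le h}$, $j\in B$, be independent centered vectors with $\|\ip y{\xi_j}\|_{L^q}\le\beta_j\|y\|$ for all $y\in\RR^h$. Let $f$ be a polynomial with coefficients $c_\omega$, in which each monomial $\omega$ has degree at most one in each vector $\xi_j$. We claim that
\begin{equation}\label{eq:hyper}
\|f\|_{L^q}^2\le\sum_\omega c_\omega^2\prod_{j\text{ occurring in }\omega}(q-1)\beta_j^2 .
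\end{equation}
Write $f=f_0+\sum_b\xi_{b,j}f_b$, where no $f_b$ involves $\xi_j$. Conditioning on the other vectors and using the triangle inequality in $L^{q/2}$ gives
\[
\Big\|\sum_b\xi_{b,j}f_b\Big\|_{L^q}^2\le\beta_j^2\sum_b\|f_b\|_{L^q}^2 .
\]
Rio's inequality and induction on the number of items prove \eqref{eq:hyper}.

Now put $\xi_{b,j}=Y_j^{(b)}-a_j$. An item has only one color, so
\[
f:=\Big\langle v,\bigotimes_bY^{(b)}\Big\rangle=\Big\langle v^\circ,\bigotimes_b(a+\xi_{b,\cdot})\Big\rangle .
\]
This is a polynomial of the above type, and its mean is $\ip v{(a^{\otimes h})^\circ}$.

Let $\Omega$ be a diagonal matrix with $\Omega_{jj}\ge(q-1)\beta_j^2$. The right side of \eqref{eq:hyper} is at most the second moment that the polynomial would have if all the $\xi_{b,j}$ were independent, centered, and of variance $\Omega_{jj}$. Applying this to $f$ and to $f-\EE f$ gives
\begin{align}
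\|f\|_{L^q}^2&\le\ip{v^\circ}{(aa^\top+\Omega)^{\otimes h}v^\circ},\label{eq:m1}\\
\|f-\EE f\|_{L^q}^2&\le\ip{v^\circ}{[(aa^\top+\Omega)^{\otimes h}-(aa^\top)^{\otimes h}]v^\circ}.\label{eq:m2}
\end{align}

(a) We have $\EE\ip y{\xi_j}^2\le\EE(\sum_by_bY_j^{(b)})^2=n\,\EE Y_j^2\,\|y\|^2$. Use \eqref{eq:m1} with $q=2$ and $\Omega=\beta^2I$.

(b) Take $Y=a$. Then $\|\xi_j\|\le n|a_j|$, so \eqref{eq:m2} holds with $q=m$ and $\Omega=n^3\diag(a_j^2)$. The Euclidean norm of this matrix is $\|\Omega\|=n^3\|a\|_4^2\le4n^3\|a\|^2/\sqrt s$. The matrix in square brackets in \eqref{eq:m2} is positive semidefinite, and its Euclidean norm is at most
\[
(\|a\|^2+\|\Omega\|)^h-\|a\|^{2h}\le8n^4\|u\|^2/\sqrt s .
\]
Moreover,
\[
\|u-u^\circ\|^2\le\binom h2\|a\|_4^4\|a\|^{2h-4}\le8n^2\|u\|^2/s.
\]
We have $\ip v{U-u}=(f-\EE f)-\ip v{u-u^\circ}$. Using $(x+y)^2\le2x^2+2y^2$ and \eqref{eq:par}, we obtain a positive semidefinite matrix $\Gamma$, not depending on $v$, such that
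\begin{equation}\label{eq:Gamma}
\|\ip v{U-u}\|_{L^m}^2\le\ip v{\Gamma v},\qquad\|\Gamma\|\le32n^4\|u\|^2/\sqrt s\le\eta^2\|u\|^2 .
\end{equation}
This implies (b).

(c) The difference equals $\ip{\Pi U}{U'-u'}+\ip{\Pi u'}{U-u}$. By (b), the second term has $L^m$ norm at most $\eta\|u\|\|u'\|$. For the first term, let $\Gamma'=\sum_i\lambda_iv_iv_i^\top$ be the spectral decomposition of the matrix in \eqref{eq:Gamma} for $U'$. Apply \eqref{eq:Gamma} conditionally on $U$, then the triangle inequality in $L^{m/2}$, and then \eqref{eq:Gamma} for $U$:
\begin{align*}
\|\ip{\Pi U}{U'-u'}\|_{L^m}^2
&\le\sum_i\lambda_i\|\ip{\Pi v_i}U\|_{L^m}^2
\le2\operatorname{tr}\big\{\Gamma'\,\Pi(uu^\top+\Gamma)\Pi\big\}\\
&\le2\|\Gamma'\|\,\|uu^\top+\Gamma\|\le4\eta^2\|u\|^2\|u'\|^2 .
\end{align*}
Adding the two bounds proves (c). \qed

\subsection{Proof of Lemma~\ref{lem:est}}

For a unit tensor $v$ of order $hm$, the statistic $\Phi\ip v{Y^{(1)}\otimes\cdots\otimes Y^{(hm)}}$ has mean $\ip v{T_h}$. By Lemma~\ref{lem:mom}(a) and \eqref{eq:M}, its second moment is at most $3^n$.

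If $h\ge2$, then $W_h^{\otimes m}$ has dimension at most $e^{404nm}=\kappa^{O(m)}$. By Markov's inequality, it suffices to average each coordinate over $\kappa^{O(m)}/\delta$ pairs. The coordinates in $W_h$ of the projection of a product $y_1\otimes\cdots\otimes y_h$ are computed recursively, from the coordinates of the projections of $y_1\otimes\cdots\otimes y_{h-1}$ on $V_{h-1}$ and of $y_h$ on $V_1$. This gives the running time.

For $h=1$, averaging would need about $J^m$ pairs. We instead show that $T_1$ has a short approximate expansion in a dictionary that can be estimated.

\paragraph{A dictionary.}
Put $\omega=e^{-250n}$, $\zeta=e^{-300n}$ and $\epsilon=\omega\zeta^2$. Let $\Sigma=\sum_\nu w_\nu a_\nu a_\nu^\top$, which has trace at most $3$ by \eqref{eq:M}. The matrix $\EE[\Phi YY^\top]$ has off-diagonal part $\Sigma^\circ$ and operator norm at most $4$. Also $\|Y\|^2\le J/\rho^2$.

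We use the matrix Bernstein inequality \citep{tropp} in the following form. Take $M$ independent copies of a positive semidefinite matrix of size at most $J$, whose operator norm is at most $b$ and whose mean has operator norm at most $4$. For $x\le1$, their average is within $x$ of the mean in operator norm, except with probability $2Je^{-cMx^2/b}$. Deleting the diagonal at most doubles an operator norm. So $\kappa^{O(1)}(J/\rho^2)\log J$ pairs give a symmetric matrix $\hat\Sigma$ with $\|\hat\Sigma-\Sigma^\circ\|_{\rm op}\le\epsilon$, except with probability $\delta/(2t)$.

Let $\calD$ be the union of the standard basis of $\RR^B$ and an orthonormal eigenbasis of $\hat\Sigma$. Let $\|x\|_{\calD}$ be the smallest $\ell_1$ norm of the coefficients in an expansion of $x$ over $\calD$. For tensors of order $m$ we use the same notation, with expansions over the at most $(2J)^m$ products of $m$ elements of $\calD$.

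\paragraph{A short expansion.}
By the Cauchy--Schwarz inequality and \eqref{eq:M}, the pairs with $w_\nu<\omega$ contribute to $T_1$ a tensor of norm at most $\kappa\sqrt\omega\,3^{n/2}\le\tau/4$.

Let $a=a_\nu$ with $w_\nu\ge\omega$. Then \eqref{eq:M} with $y=n$ gives $\|a\|+1\le e^{126}$. Put $z=(\Sigma+\epsilon I)^{-1}a$. Since $aa^\top\preceq\Sigma/\omega$,
\[
\|z\|^2\le\frac1\omega\max_{x\ge0}\frac x{(x+\epsilon)^2}\le\frac1{(\omega\zeta)^2},\qquad\|a-\Sigma z\|=\epsilon\|z\|\le\zeta .
\]
Let $\hat\Sigma_>$ be the part of $\hat\Sigma$ with eigenvalues larger than $2\epsilon$ in absolute value. Then $\|\hat\Sigma_>-\Sigma^\circ\|_{\rm op}\le3\epsilon$, and Weyl's inequality gives $\|\hat\Sigma_>\|\le2\|\Sigma^\circ\|\le6$. The vector $\tilde a=\diag(\Sigma)z+\hat\Sigma_>z$ therefore satisfies
\[
\|\tilde a-a\|\le4\zeta,\qquad
\|\tilde a\|_{\calD}\le(\operatorname{tr}\Sigma+\|\hat\Sigma_>\|)\|z\|\le9/(\omega\zeta).
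\]

Write $a=a_++a_-$, where $a_+$ keeps the entries of magnitude at least $\zeta$. Then $\|a_+\|_1\le\|a\|^2/\zeta$. For a vector $x$, define
\[
\Psi(x)=\sum_{I\subset[m]}(a_+^{\otimes I})^\circ\otimes x^{\otimes([m]\setminus I)},
\]
where each factor occupies the indicated modes. The tensor $\Psi(a_-)$ differs from $(a^{\otimes m})^\circ$ only at entries that repeat an index $j$ with $|a_j|<\zeta$. Hence
\[
\|\Psi(a_-)-(a^{\otimes m})^\circ\|\le m\zeta\|a\|^{m-1}.
\]
Replacing $a_-$ by $\tilde a-a_+$ changes $\Psi$ by at most $2^m\cdot4m\zeta(\|a\|+1)^m$. These two errors add up to at most $\zeta e^{130n}\le\tau/4$. Finally,
\[
\|\Psi(\tilde a-a_+)\|_{\calD}\le(2\|a_+\|_1+\|\tilde a\|_{\calD})^m\le\Lambda:=e^{600nm}.
\]
Summing over $\nu$ with the weights $w_\nu$, we find a tensor $T'$ with $\|T'-T_1\|\le\tau/2$ and $\|T'\|_{\calD}\le\Lambda=\kappa^{O(m)}$.

\paragraph{Constrained least squares.}
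For each product $v$ of $m$ elements of $\calD$, estimate $\ip v{T_1}$ by the median $\hat t_v$ of $O(m\log J)$ averages, each taken over $\kappa^{O(m)}$ fresh pairs. The same pairs serve for all $v$. By Chebyshev's inequality, Hoeffding's inequality and a union bound, all errors are at most $\tau^2/(8\Lambda)$, except with probability $\delta/(2t)$.

Minimize the convex quadratic function
\[
\Big\|\sum_vc_vv\Big\|^2-2\sum_vc_v\hat t_v\qquad\text{over }\|c\|_1\le\Lambda
\]
to within $\tau^2/4$, and put $\hat T_1=\sum_vc_vv$. This takes time $(J\kappa)^{O(m)}$, for example by the Frank--Wolfe method. On the feasible set, the objective is within $\tau^2/4$ of $\|\sum_vc_vv-T_1\|^2-\|T_1\|^2$. Comparing with $T'$ gives
\[
\|\hat T_1-T_1\|^2\le\|T'-T_1\|^2+3\tau^2/4\le\tau^2 ,
\]
as required. \qed

\end{document}
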